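\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}

\DeclareMathOperator*{\E}{\mathbb E}
\newcommand{\ed}{\mathsf{ed}}
\newcommand{\id}{\mathsf{id}}
\newcommand{\LCS}{\mathsf{LCS}}
\newcommand{\bin}{\{0,1\}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Qscr}{\mathscr{Q}}
\newcommand{\Ccal}{\mathcal{C}}
\newcommand{\Dcal}{\mathcal{D}}
\newcommand{\Hcal}{\mathcal{H}}
\newcommand{\Pcal}{\mathcal{P}}
\newcommand{\step}[1]{\paragraph*{\fbox{#1}}}

\title{Lower Bounds for Streaming and Sketching Edit Distance}
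\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a polynomial space lower bound for approximating edit distance in a stream. An algorithm reads $x\in\bin^n$ and then $y\in\bin^n$, once each, and must estimate $\ed(x,y)$ within a factor $\alpha$. We show that for every constant $\alpha$ it needs $n^{1/3-o(1)}$ bits of memory. The best published bound that we know of is $\Omega(\log n/\log\log n)$.

Jin, Nelson, and Wu (STACS 2021) conjectured that a sketch recovering an optimal edit sequence of cost at most $k$ needs $\tilde\Omega(k^2)$ bits. Kouck\'y and Saks (STOC 2024) disproved this for unit costs. We show that it is true for weighted edit distance: both the sketch size and the one-pass space are $\tilde\Theta(k^2)$, while one-way communication takes only $\tilde O(k)$ bits.

Both streaming bounds come from one simulation, which turns any one-pass algorithm with $s$ bits of memory into a simultaneous sketch of $s+5$ bits for strings that are $O(s)$ times shorter.
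\end{abstract}

\section{Introduction}\label{sec:intro}

The edit distance $\ed(x,y)$ counts the fewest insertions, deletions, and substitutions of letters that turn $x$ into $y$. How little can one remember about a string and still compare it with another? This question has been studied in three models. In \emph{one-way communication}, Alice sends a message about $x$ to Bob, who holds $y$. In \emph{one-pass streaming}, an algorithm with a small memory reads $x$ and then $y$. In \emph{sketching}, Alice and Bob each send a message to a referee who sees neither string. Randomness is public in all three.

Under the promise $\ed(x,y)\le k$, one-way communication takes $O(k\log n)$ bits \cite{Orl91,Hae19}. Belazzougui and Zhang \cite{BZ16} found the first sketch of size $\mathrm{poly}(k\log n)$. Jin, Nelson, and Wu \cite{JNW21} reduced its size to $\tilde O(k^3)$,\footnote{The notation $\tilde O$, $\tilde\Omega$, $\tilde\Theta$ ignores factors polylogarithmic in $n$.} and later work reached $\tilde O(k^2)$ \cite{KPS21,BK23}. All these sketches can be computed in a stream. Kouck\'y and Saks \cite{KS24} then obtained size $k\cdot2^{O(\sqrt{\log n\log\log n})}$, which refutes the $\tilde\Omega(k^2)$ lower bound conjectured in \cite{JNW21}.

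Jin, Nelson, and Wu also raised the question of what is gained by asking only for a constant-factor approximation. The embedding of Ostrovsky and Rabani \cite{OR07} gives very small sketches with approximation factor $2^{O(\sqrt{\log n\log\log n})}$, and no embedding into $\ell_1$ does better \cite{OAI26}. This does not limit general algorithms. For constant factors, the best published space lower bound that we know of is $\Omega(\log n/\log\log n)$, due to Andoni, Jayram, and P\u{a}tra\c{s}cu \cite{AJP10} following \cite{AK10}. The randomized bounds of Li and Zheng \cite{LZ21} for factor $1+\epsilon$ grow only as $\epsilon\to0$. All of these lower bounds hold already for one-way communication, so none of them uses the fact that the reader of $y$ is short of memory too.

We also study the exact problem with general edit costs, as formulated in \cite{DGHKS23}. A weight function $w$ gives each edit a cost in $[1,\infty]$, depending on the letters involved, and $\ed^w(x,y)$ is the least cost of an alignment.

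\begin{definition}[Problem $\Qscr^w_{n,k}$]
The input is a pair $x,y\in\Sigma^n$. If $\ed^w(x,y)\le k$, the answer is the edit sequence of an optimal alignment. Otherwise the answer is ``error''. For unit costs we write $\Qscr_{n,k}$; this is the problem of \cite{JNW21}.
\end{definition}

\paragraph{Main contribution.}
Our first result concerns the ordinary, unit-cost distance. Throughout, the error probability is at most $1/3$ unless stated otherwise.

\begin{theorem}\label{thm:approx}
Fix $\alpha\ge1$ and $\gamma>0$. For all sufficiently large $n$, a one-pass algorithm that, given $x,y\in\bin^n$, outputs a number between $\ed(x,y)$ and $\alpha\cdot\ed(x,y)$ must use at least $n^{1/3-\gamma}$ bits of memory.
\end{theorem}

Our second result shows that the quadratic conjecture is right for weighted edit distance.

\begin{theorem}\label{thm:weighted}
There is an absolute constant $C$ for which the following hold.
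\begin{enumerate}[label=(\arabic*)]
\item For a fixed symmetric weight function $w$ on five letters, with costs in $\{1,\infty\}$, problem $\Qscr^w_{n,k}$ needs sketches of $\Omega(k^2)$ bits when $n\ge Ck^3$, and one-pass memory $\Omega(k^2)$ when $n\ge Ck^5$.
\item For every weight function on an alphabet of size $\mathrm{poly}(n)$, problem $\Qscr^w_{n,k}$ can be solved with $O(k^2\log^4n)$ bits in both models.
\item For a weight function on $O(\sqrt k)$ letters, merely distinguishing $\ed^w(x,y)\le k$ from $\ed^w(x,y)=\infty$ needs $\Omega(k^{3/2})$ bits in both models, for the same ranges of $n$ as in Item (1).
\end{enumerate}
\end{theorem}

Since $\ed\le\ed^w$, one-way communication still solves $\Qscr^w_{n,k}$ with $O(k\log n)$ bits, so the gap between the models is quadratic. Item (2) is an adaptation of the method of \cite{BK23} and serves to show that Item (1) is tight.

The streaming bounds rest on a general simulation of streaming by sketching (Theorem~\ref{thm:simulation}). It also shows that streaming cannot beat sketching for $\Qscr_{n,k}$ (Corollary~\ref{cor:exact}). We do not settle whether $\Qscr_{n,k}$ has sketches of size $\tilde O(k)$, and we do not prove that the exponent $1/3$ is optimal.

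\subsection{Proof Overview}\label{sec:overview}

\paragraph{From streaming to sketching.}
A streaming algorithm seems stronger than a sketch, because it can consult its summary of $x$ while reading $y$. We remove this advantage by hiding the instance among $O(s)$ random records that are the same in both strings. The memory state after the first string is then nearly independent of the real record, so it can be sampled with public coins. Bob runs the algorithm from that state through his record. Alice sends the name of a random suffix that makes the public state correct for her record, and the referee finishes the run on that suffix.

The closest earlier results convert turnstile algorithms into linear sketches \cite{LNW14,AHLW16,KP20}. They rely on additive updates, which strings do not have. Alice's step is rejection sampling, as in \cite{HJMR10}.

\paragraph{Approximation.}
Both strings consist of $M$ gadgets, and one list is rotated by a hidden amount. Corresponding gadgets are either all close or all far. We arrange that the two cases look alike unless both messages say a lot about one corresponding pair. Each message can do so for about $s$ gadgets, so the birthday paradox suggests $s\ge\sqrt M$, a barrier familiar from sketches for cyclic shifts \cite{GKKPU20}. The simulation multiplies the length by $s$, which gives the exponent $1/3$.

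The parties could evade the birthday paradox by choosing gadgets according to their content, as in min-hashing. To stop this, the noise between close gadgets must be extremely hypercontractive, although it moves a gadget only slightly. Such noise exists in $\ell_\infty$, with doubly exponential probabilities as in \cite{ACP08}. To make the two cases look alike, we take quotients by linear codes, following Khot and Naor \cite{KN06}.

We then need to realize both geometries by strings. The device of listing translates of a word in rows separated by long markers, so that a translation becomes a cheap shift, is taken from \cite{OAI26}. We show that it can add a shortcut of any prescribed small length to a metric \emph{with no increase in distortion}. It can therefore be repeated as often as needed.

\paragraph{Weights.}
If the triangle inequality fails, one edit by Alice and one by Bob can be harmless separately and together force a detour that spells out $k$ letters. We build $\Theta(k)$ inputs for each party such that every pair reveals a different secret of $\Theta(k)$ bits. The counting argument of Babai, G\'al, Kimmel, and Lokam \cite{BGKL03} then applies.

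\paragraph{Organization.}
Section~\ref{sec:prelim} fixes definitions, and Section~\ref{sec:simulation} proves the simulation. Section~\ref{sec:approx} proves Theorem~\ref{thm:approx}, using gadgets that are built in Section~\ref{sec:gadgets}. Section~\ref{sec:weighted} proves the lower bounds for weights, and Section~\ref{sec:discussion} lists open problems. The reduction to binary strings and the upper bound are in the appendix.

\section{Preliminaries}\label{sec:prelim}

\subsection{Models}

A \emph{one-pass algorithm with $s$ bits} reads $x$ and then $y$, letter by letter, and keeps $s\ge1$ bits between letters. It knows its position in the stream and has free access to an unlimited random string. Its transitions and its output are arbitrary functions, so our lower bounds do not restrict time or uniformity. A \emph{sketch of size $s$} consists of two $s$-bit messages, computed from $x$ and from $y$ with public coins, and a rule by which the referee answers from the messages and the coins.

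\subsection{Edit Distance}

An \emph{alignment} of $x$ and $y$ is a non-crossing matching between their positions. An aligned pair of equal letters is free. Every other aligned pair is a substitution, an unaligned letter of $x$ is a deletion, and an unaligned letter of $y$ is an insertion. The \emph{edit sequence} lists these edits with their positions and with the letters of $y$ that they create. The triangle inequality is not assumed for $w$.

For unit costs it is convenient to use the indel metric $\id(x,y)=|x|+|y|-2\LCS(x,y)$, where $\LCS$ is the length of a longest common subsequence. We use the standard facts that $\id/2\le\ed\le\id$ and $\ed(uxv,uyv)=\ed(x,y)$. The next lemma is proved in Appendix~\ref{app:binary}.

\begin{lemma}\label{lem:binary}
For every alphabet $\Gamma$ with $|\Gamma|\ge2$ there is a letter-by-letter encoding $\mathsf{enc}\colon\Gamma\to\bin^L$ with $L=O(\log|\Gamma|)$ such that all $x,y$ of equal length satisfy
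\[
\frac{L}{6000}\cdot\id(x,y)\le\id(\mathsf{enc}(x),\mathsf{enc}(y))\le L\cdot\id(x,y).
\]
\end{lemma}

\subsection{Hypercontractivity}

Let $(\Omega,\pi)$ be a finite probability space. Norms and inner products of functions are taken with respect to $\pi$. A \emph{coupling} $T$ is a distribution of pairs $(a,b)$ with both marginals equal to $\pi$. We identify it with the Markov operator $(Tg)(a)=\E[g(b)\mid a]$.

\begin{definition}[Hypercontractive coupling]
Let $0<\eta\le1/4$ and $p=1+\eta$. A coupling $T$ is \emph{$\eta$-hypercontractive} if $\langle f,Tg\rangle\le\|f\|_p\|g\|_p$ for all $f,g\ge0$.
\end{definition}

\begin{fact}\label{fct:hyper}
The following hold.
\begin{enumerate}[label=(\arabic*)]
\item A product of $\eta$-hypercontractive couplings is $\eta$-hypercontractive.
\item If $(a,b)$ is drawn from an $\eta$-hypercontractive coupling and $A$ is independent of $b$ given $a$, then $I(A;b)\le\eta\cdot I(A;a)$.
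\item For $1<p\le2$ and every real $f$, we have $(\E f)^2+(p-1)\|f-\E f\|_p^2\le\|f\|_p^2$.
\end{enumerate}
\end{fact}

Item (1) is the usual tensorization \cite[Chapter 9]{OD14}, and Item (3) is the commutative case of the inequality of Ricard and Xu \cite{RX16}. Item (2) goes back to \cite{AG76} and has a short proof. Let $Q$ be the law of $(a,b)$ given a value of $A$, with marginals $Q_1,Q_2$. Put $f=(Q_1/\pi)^{1/p}$ and $g=(Q_2/\pi)^{1/p}$, so that $\langle f,Tg\rangle\le1$. The variational formula for relative entropy gives
\[
\tfrac1p\mathrm{KL}(Q_1\|\pi)+\tfrac1p\mathrm{KL}(Q_2\|\pi)=\E_Q\ln(fg)\le\mathrm{KL}(Q\|T)=\mathrm{KL}(Q_1\|\pi).
\]
Rearranging and averaging over $A$ proves the claim.

\section{From Streaming to Sketching}\label{sec:simulation}

Consider a problem given by a set $\Pcal\subseteq\Sigma^n\times\Sigma^n$ of promised pairs, a finite set of possible answers, and a specification of the correct answers for each promised pair. A \emph{record} is a string that is the first component of a promised pair.

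\begin{definition}[Padding]
An \emph{$N$-padding} of $(x,y)\in\Pcal$ is a pair $(uxv,uyv)$, where $u$ and $v$ are concatenations of records, $N-1$ in total. A one-pass algorithm \emph{solves $N$-paddings} if there is a rule that computes an answer from its output, $u$, and $v$, and on every $N$-padding this answer is correct for $(x,y)$ with probability at least $2/3$.
\end{definition}

\begin{theorem}\label{thm:simulation}
If a one-pass algorithm with $s$ bits solves $400s$-paddings, then the problem has a sketch of size $s+5$ with error at most $2/5$.
\end{theorem}

\begin{proof}
Let $N=400s$. By the minimax theorem, it is enough to obtain average error $2/5$ under an arbitrary distribution $\mu$ on $\Pcal$. Let $\mu_1$ be its first marginal.

Draw $X_1,\dots,X_N$ independently from $\mu_1$ and draw $i$ uniformly from $\{1,\dots,N\}$. Put $x=X_i$, $u=X_1\cdots X_{i-1}$, and $v=X_{i+1}\cdots X_N$, and draw $y$ from $\mu$ conditioned on $x$. Fix the coins of the algorithm so that it fails on this random padding with probability at most $1/3$. Let $m$ be its state after reading $uxv$. We call this the \emph{true experiment}.

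\step{The protocol.}
The public coins sample $(i,u,m)$ from its marginal in the true experiment, independently of the parties' inputs. They also sample an infinite list $v_1,v_2,\dots$ of independent suffixes, each made of $N-i$ independent samples of $\mu_1$.
\begin{itemize}
\item Alice finds the least $t$ such that reading $uxv_t$ leads to state $m$. She sends $t$ if $t\le2^{s+5}$, and anything otherwise.
\item Bob starts the algorithm in state $m$ at the beginning of the second string, feeds it $uy$, and sends the resulting state.
\item The referee resumes from Bob's state, feeds the algorithm $v_t$, and computes an answer from the output, $u$, and $v_t$.
\end{itemize}

\step{Analysis with the true joint law.}
Suppose first that $(i,u,m,x,y)$ is distributed as in the true experiment. Then $v_t$ is a random suffix conditioned on leading from $ux$ to $m$. This is exactly the law of $v$ given $(i,u,m,x,y)$. So without the bound on $t$, the protocol reproduces the true experiment and fails with probability at most $1/3$. Also
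\[
\E[t]=\E\left[\frac1{\Pr[m\mid i,u,x]}\right]\le2^s,
\]
because $m$ takes at most $2^s$ values. Thus $t$ exceeds the bound with probability at most $1/32$.

\step{Passing to independent coins.}
In the true experiment $(x,y)$ is independent of $(i,u)$, and $y$ is independent of $(i,u,m)$ given $x$. By the chain rule, in bits,
\[
I(x,y;\,i,u,m)=I(x;m\mid i,u)=\frac1N\sum_{j=1}^NI(X_j;m\mid X_1,\dots,X_{j-1})\le\frac sN=\frac1{400}.
\]
By Pinsker's inequality, making $(i,u,m)$ independent of $(x,y)$ changes their joint law by at most $\sqrt{(\ln2)/800}<0.03$ in total variation. The protocol's error is therefore at most $1/3+1/32+0.03<2/5$.
\end{proof}

An algorithm for longer strings can also be used, by appending one fixed suffix to both inputs. We do this without further comment.

\begin{corollary}\label{cor:exact}
If $\Qscr_{n',k}$ has a one-pass algorithm with $s$ bits and $n'\ge400sn$, then $\Qscr_{n,k}$ has a sketch of size $s+5$ with error at most $2/5$.
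\end{corollary}

\begin{proof}
Padding preserves $\ed$, so we only need to turn an optimal alignment of $uxv$ and $uyv$ into one of $x$ and $y$. Keep the aligned pairs with both ends in $x$ and $y$, and delete or insert all other letters of $x$ and $y$. Each inserted letter is either named in the original edit sequence or matched to a letter of $u$ or $v$, so it is known.

To see that the cost does not grow, view the alignment as a lattice path and consider the square spanned by $x$ and $y$. If the path enters this square at distance $j$ from its first corner, it has already made at least $j$ insertions or deletions, and the new path makes exactly $j$. The same holds at the exit. A path that misses the square costs more than $2n$, and then the new path costs $2n$.
\end{proof}

\section{Approximating Edit Distance}\label{sec:approx}

\subsection{General Framework}

Fix $0<\eta\le1/4$ and an integer $D\ge10^6$. In this section and the next, asymptotic notation refers to $M\to\infty$ with $\eta$ and $D$ fixed. The gadgets that we need are summarized below and built in Section~\ref{sec:gadgets}.

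\begin{construction}[Gadgets]\label{con:gadget}
For every large $M$ there are a finite probability space $(\Omega,\pi)$, couplings $T,S_0,S_1$, a map $W\colon\Omega\to\Gamma^\ell$, and an integer $1\le\kappa\le\ell$ with the following properties, where $K_b=TS_bT$.
\begin{enumerate}[label=(\arabic*)]
\item The coupling $T$ is symmetric, and $T,S_0,S_1$ are $\eta$-hypercontractive.
\item $\|K_0-K_1\|_{2\to2}\le M^{-2}$.
\item Every pair $(\omega,\omega')$ in the support of $K_0$ has $\id(W(\omega),W(\omega'))\le48\kappa/D$.
\item If $(\omega,\omega')$ is drawn from $K_1$ or from $\pi\times\pi$, then $\id(W(\omega),W(\omega'))\ge\kappa/5000$ with probability at least $1-M^{-3}$.
\item $\ell=M^{o(1)}$ and $|\Gamma|=O(\log^2M)$.
\end{enumerate}
\end{construction}

For $1\le Q\le M$ and $b\in\bin$, define a distribution $\Dcal_b$ as follows. Draw $\Delta$ uniformly from $\{0,\dots,Q-1\}$. Then draw the pairs $(X_{j+\Delta},Y_j)$, for $j\in\mathbb Z_M$, independently from $K_b$.

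\begin{lemma}[Key Lemma]\label{lem:key}
Assume Items (1) and (2) of Construction~\ref{con:gadget}. Let $A$ be an $s$-bit function of $X$ and let $B$ be an $s$-bit function of $Y$. Then the laws of $(A,B)$ under $\Dcal_0$ and $\Dcal_1$ are within total variation distance
\[
\frac eM+\frac{M^{2\eta}s^2}{Q}.
\]
\end{lemma}

The following lemma lets us put gadgets side by side. It is a version of the marked-payload lemma of \cite{OAI26} that has no multiplicative loss and charges for a shift.

\begin{lemma}[Rows]\label{lem:rows}
Let $U_1,\dots,U_R,V_1,\dots,V_R\in\Gamma^\ell$ and $\#\notin\Gamma$. Suppose that $\id(U_a,V_a)\ge\beta_0$ for all $a$, and that $\id(U_a,V_b)\ge\beta$ for all $a,b$, where $\beta\le\ell$. Then
\[
\id\big(U_1\#^{3\ell}\cdots U_R\#^{3\ell},\;V_1\#^{3\ell}\cdots V_R\#^{3\ell}\big)\ge\min\{R\beta_0,\;R\beta+\ell\}.
\]
\end{lemma}

\begin{proof}
Fix a common subsequence; we count the unmatched letters of both strings. Form a bipartite graph on the $2R$ rows, joining $U_a$ and $V_b$ if they share a matched pair of letters. Consider its components.

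An isolated row has $\ell$ unmatched letters. A component that is a single edge has at least $\beta$. Now take a component with $c\ge3$ rows, and let $V_b$ be one of its rows other than its last $V$-row. By connectivity, some $U_a$ has matches on both sides of the marker $\#^{3\ell}$ that follows $V_b$. Since $U_a$ contains no $\#$, this marker is entirely unmatched. The same holds for the $U$-rows. So the component accounts for $c-2\ge c/3$ markers, that is, for at least $c\ell$ unmatched letters. Different components account for different markers.

Let $R-h$ be the number of single-edge components. If $h=0$, the graph is a non-crossing perfect matching. It joins each $U_a$ to $V_a$, and the count is at least $R\beta_0$. Otherwise the count is at least $(R-h)\beta+2h\ell\ge R\beta+\ell$.
\end{proof}

With these statements we can prove the first main theorem.

\begin{proof}[Proof of Theorem~\ref{thm:approx}]
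Set $\eta=\min\{\gamma,1/4\}$, $D=\lceil10^{10}\alpha\rceil$, and $Q=\lceil\kappa M/(D\ell)\rceil=M^{1-o(1)}$. Given $(X,Y)$, let
\[
x=W(X_1)\#^{3\ell}\cdots W(X_M)\#^{3\ell},\qquad y=W(Y_1)\#^{3\ell}\cdots W(Y_M)\#^{3\ell},
\]
where $\#$ is a new letter. Let $x',y'$ be their encodings from Lemma~\ref{lem:binary}. These are binary strings of length $n_0=4\ell ML=M^{1+o(1)}$.

\step{The gap.}
Under $\Dcal_0$, rotating $x$ by $\Delta$ rows costs at most $8\ell\Delta\le8\kappa M/D$. Editing the rows one at a time then costs at most $48\kappa M/D$. Hence $\ed(x',y')\le56L\kappa M/D$.

Under $\Dcal_1$, each pair $(X_i,Y_j)$ has law $K_1$ or $\pi\times\pi$. By Item (4) and a union bound, with probability at least $1-1/M$ all $M^2$ pairs of rows are at distance at least $\kappa/5000$. Lemma~\ref{lem:rows} then gives $\id(x,y)\ge\kappa M/5000$, so $\ed(x',y')\ge L\kappa M/(6\cdot10^7)$.

The second threshold is more than $\alpha$ times the first. Let $\Pcal$ be the promise problem of deciding which of the two holds for a pair of binary strings of length $n_0$.

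\step{Applying the simulation.}
Choose $M$ as large as possible subject to $400\sqrt M\cdot n_0\le n$. Then $M=n^{2/3-o(1)}$. Suppose that a one-pass $\alpha$-approximation for length $n$ uses $s$ bits. If $s>\sqrt M$, we are done. Otherwise it solves $400s$-paddings of $\Pcal$, since padding preserves $\ed$.

Theorem~\ref{thm:simulation} gives a sketch of size $s+5$ with error $2/5$. For some fixing of its coins, the referee distinguishes $\Dcal_0$ from $\Dcal_1$ with advantage at least $1/5-1/M$. By Lemma~\ref{lem:key}, $M^{2\eta}(s+5)^2/Q\ge1/6$ for large $M$. Therefore
\[
s\ge M^{1/2-\eta-o(1)}=n^{1/3-2\eta/3-o(1)}\ge n^{1/3-\gamma}.\qedhere
\]
\end{proof}

\subsection{Proof of Lemma~\ref{lem:key}}

As in direct-sum arguments for information cost \cite{BJKS04,AJP10}, we condition on auxiliary variables that make the two inputs independent. Information is measured in nats in this subsection.

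\begin{proof}
Generate each pair through a Markov chain $X_{j+\Delta}\to Z_{j+\Delta}\to Z'_j\to Y_j$ with transitions $T,S_b,T$. The pairs $(X_i,Z_i)$ are independent with law $T$, and so are the pairs $(Y_j,Z'_j)$. This remains true for every $\Delta$, and even if $b$ varies with $j$. We write $Z_{-i}$ for $Z$ without its $i$-th entry.

\step{Few positions are heavy.}
Let $f_A$ be the density, with respect to $\pi$, of $X_i$ given $A$ and $Z_{-i}$; the notation suppresses $i$ and $Z_{-i}$. Say that $i$ is \emph{heavy for Alice} if $f_A(X_i)>e^2$, and let $a_i$ be the probability of this event. The function $t\ln t-t+1$ is nonnegative, and it is at least $t$ for $t>e^2$. As $X_i$ is independent of $Z_{-i}$, this gives
\[
a_i\le I(A;X_i\mid Z_{-i}).
\]
Given $Z_{-i}$, the message $A$ is independent of $Z_i$ conditioned on $X_i$. So by Fact~\ref{fct:hyper}(2),
\[
I(A;X_i\mid Z)=I(A;X_i\mid Z_{-i})-I(A;Z_i\mid Z_{-i})\ge(1-\eta)\,I(A;X_i\mid Z_{-i}).
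\]
The $X_i$ are independent given $Z$, so $\sum_iI(A;X_i\mid Z)\le I(A;X\mid Z)\le s\ln2$. It follows that $\sum_ia_i\le s$. Define $g_B$ and $b_j$ for Bob in the same way, using $Y_j$ and $Z'_{-j}$. Then $\sum_jb_j\le s$.

\step{Changing one pair.}
Fix $\Delta$, and pass from $\Dcal_0$ to $\Dcal_1$ by replacing $S_0$ with $S_1$ at one index $j$ at a time. Put $i=j+\Delta$. We claim that this step changes the law of $(A,B)$ by at most
\begin{equation}\label{eq:hybrid}
eM^{-2}+(a_ib_j)^{1/p}.
\end{equation}

Condition on the \emph{context} $(Z_{-i},Z'_{-j})$, which has the same law before and after the step. Now $X_{-i}$, $Y_{-j}$, and $(X_i,Y_j)$ are independent. Let $P(A)$ and $P(B)$ be the conditional probabilities of the two messages. If $(X_i,Y_j)$ has law $K_b$, then the pair $(A,B)$ has probability $P(A)P(B)\langle f_A,K_bg_B\rangle$. With $F=K_0-K_1$, twice the conditional change is
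\[
\sum_{A,B}P(A)P(B)\,|\langle f_A,Fg_B\rangle|.
\]
Write $f_A=f_A^{\rm lo}+f_A^{\rm hi}$, where $f_A^{\rm hi}$ keeps the values above $e^2$, and split $g_B$ likewise. We use
\[
\langle f_A,Fg_B\rangle=\langle f_A^{\rm lo},Fg_B\rangle+\langle f_A^{\rm hi},Fg_B^{\rm lo}\rangle+\langle f_A^{\rm hi},Fg_B^{\rm hi}\rangle.
\]

For the first term, note that $\sum_BP(B)g_B=1$ pointwise and $\|f_A^{\rm lo}\|_2\le e$. Hence for every $A$,
\[
\sum_BP(B)\,|\langle f_A^{\rm lo},Fg_B\rangle|\le\|F^*f_A^{\rm lo}\|_1\le\|F^*f_A^{\rm lo}\|_2\le eM^{-2}.
\]
The second term is bounded in the same way, using $\sum_AP(A)f_A^{\rm hi}\le1$.

The third term contributes at most $\langle\bar f,K_0\bar g\rangle+\langle\bar f,K_1\bar g\rangle$, where $\bar f=\sum_AP(A)f_A^{\rm hi}$ and $\bar g=\sum_BP(B)g_B^{\rm hi}$. We now average over the context. As a function of $(X_i,Z_{-i})$, the quantity $\bar f$ takes values in $[0,1]$ and has mean $a_i$. Likewise $\bar g$ is a $[0,1]$-valued function of $(Y_j,Z'_{-j})$ with mean $b_j$.

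The joint law of these two tuples is a product of one copy of $K_b$ and $M-1$ copies of $S_0$ or $S_1$. Each factor is $\eta$-hypercontractive; for $K_b$ this holds because $T$ is a contraction in $L^p$. By Fact~\ref{fct:hyper}(1), each of the two inner products has average at most $\|\bar f\|_p\|\bar g\|_p\le(a_ib_j)^{1/p}$. This proves \eqref{eq:hybrid}.

\step{Final bounds.}
Sum \eqref{eq:hybrid} over $j$ and average over $\Delta$. Each pair $(i,j)$ arises for at most one $\Delta$. By H\"older's inequality, the total is at most
\[
\frac eM+\frac1Q\Big(\sum_ia_i^{1/p}\Big)\Big(\sum_jb_j^{1/p}\Big)\le\frac eM+\frac{(M^{1-1/p}s^{1/p})^2}Q\le\frac eM+\frac{M^{2\eta}s^2}Q.\qedhere
\]
\end{proof}

\section{Construction of the Gadgets}\label{sec:gadgets}

We first show how to build metrics out of strings, then find a suitable noise in $\ell_\infty$, and finally combine the two with linear codes.

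\subsection{Representing Metrics by Strings}

\begin{definition}[Representation]
Let $d\colon\Omega\times\Omega\to[0,1]$ be a function on a finite set. A map $W\colon\Omega\to\Gamma^\ell$ \emph{represents $d$ at scale $\kappa$}, where $1\le\kappa\le\ell$ is an integer, if
\[
\kappa\,d(a,b)\le\id(W(a),W(b))\le16\kappa\,d(a,b)\qquad\text{for all }a,b\in\Omega.
\]
A \emph{symmetry} of $d$ is a permutation $\tau$ of $\Omega$ with $d(\tau a,\tau b)=d(a,b)$ for all $a,b$.
\end{definition}

\begin{lemma}\label{lem:closure}
Suppose that $d$ is represented with length $\ell$ at scale $\kappa$.
\begin{enumerate}[label=(\arabic*)]
\item \emph{Averages.} The function $\frac1r\sum_{i=1}^rd(a_i,b_i)$ on $\Omega^r$ is represented with length $r\ell$ at scale $r\kappa$, using $r$ times as many letters.
\item \emph{Shortcuts.} Let $\tau$ be a symmetry with $\tau^2=1$, and let $0<\theta\le1/2$. Then
\[
d'(a,b)=\min\{d(a,b),\;\theta+d(a,\tau b)\}
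\]
is represented, using one more letter, with length $\ell'\le4\ell^2/(\kappa\theta)$ at a scale $\kappa'$ satisfying $\ell'/\kappa'=4\ell/\kappa$. Every symmetry of $d$ that commutes with $\tau$ is a symmetry of $d'$.
\end{enumerate}
\end{lemma}

\begin{proof}
For Item (1), concatenate $r$ words over disjoint copies of the alphabet. Their indel distances add.

For Item (2), let $R=\lfloor\ell/(2\kappa\theta)\rfloor\ge1$, take a new letter $\#$, and put
\[
W'(a)=\big(W(a)\,\#^{3\ell}\,W(\tau a)\,\#^{3\ell}\big)^R,\qquad\ell'=8R\ell,\qquad\kappa'=2R\kappa.
\]
By the choice of $R$ we have $\ell/2\le\kappa'\theta\le\ell$.

Editing row by row gives $\id(W'(a),W'(b))\le16\kappa'd(a,b)$. Moving the first row and its marker to the end gives $\id(W'(\tau b),W'(b))\le8\ell\le16\kappa'\theta$. Together with the triangle inequality for $\id$, these prove the upper bound.

For the lower bound, apply Lemma~\ref{lem:rows} to the $2R$ rows, with $\beta_0=\kappa\,d(a,b)$ and $\beta=\kappa\min\{d(a,b),d(a,\tau b)\}\le\ell$. Since $\ell\ge\kappa'\theta$, we obtain
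\[
\id(W'(a),W'(b))\ge\min\{2R\beta_0,\;2R\beta+\ell\}\ge\kappa'd'(a,b).
\]
The remaining statements are immediate.
\end{proof}

If we add shortcuts for commuting involutive symmetries $\tau_1,\dots,\tau_m$, with lengths $\theta_1,\dots,\theta_m$, the resulting function is
\begin{equation}\label{eq:shortcuts}
(a,b)\mapsto\min_{J\subseteq\{1,\dots,m\}}\Big(\sum_{j\in J}\theta_j+d\Big(a,\Big(\prod_{j\in J}\tau_j\Big)b\Big)\Big).
\end{equation}

\begin{corollary}\label{cor:universal}
Every metric $\rho$ on a finite set $V$ with values in $[0,1/2]$ has a representation.
\end{corollary}

\begin{proof}
We realize the classical Graev metric on $\F_2^V$. Start from the function that equals $1$ on all pairs of distinct vectors and $0$ on equal ones. One-letter words represent it with $\ell=\kappa=1$. For every two distinct points $a,b\in V$, add translation by $e_a+e_b$ as a shortcut of length $\rho(a,b)$.

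A set of pairs whose translations sum to $e_a+e_b$ contains a path from $a$ to $b$, so its total length is at least $\rho(a,b)$. Any other set contributes at least $1$ in \eqref{eq:shortcuts}. Hence \eqref{eq:shortcuts} equals $\rho(a,b)$ at $(e_a,e_b)$. Restrict the representation to the unit vectors.
\end{proof}

\subsection{A Hypercontractive Step on a Path}

\begin{lemma}\label{lem:path}
There is a symmetric coupling $T_0$ on $\{-D,\dots,D\}$, with a marginal $\pi_0$ of full support, such that
\begin{enumerate}[label=(\arabic*)]
\item $T_0$ is invariant under $(a,b)\mapsto(-a,-b)$ and is supported on pairs with $|a-b|\le1$;
\item $T_0$ is $\eta$-hypercontractive, and its $L^2$ norm on functions of mean zero is at most $1/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\epsilon>0$ be small, and put $q_i=\epsilon^{(2/\eta)^i}$. For $1\le i\le D$, give mass $q_i$ to each of the four pairs $\pm(i,i-1)$ and $\pm(i-1,i)$. Give the remaining mass to $(0,0)$. Item (1) is clear. We also have $q_i\le\pi_0(\pm i)\le2q_i$ for $i\ge1$, and $\pi_0(0)\to1$ as $\epsilon\to0$.

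Every function satisfies $|f(a)|\le\pi_0(a)^{-1/p}\|f\|_p$. So for $f,g$ of mean zero,
\begin{equation}\label{eq:delta}
|\langle f,T_0g\rangle|\le\delta\,\|f\|_p\|g\|_p,\qquad\text{where}\quad\delta=\sum_{a,b}\frac{|T_0(a,b)-\pi_0(a)\pi_0(b)|}{(\pi_0(a)\pi_0(b))^{1/p}}.
\end{equation}
We check that $\delta\to0$ as $\epsilon\to0$. The term for $(0,0)$ tends to zero. For every other pair, $(\pi_0(a)\pi_0(b))^{1-1/p}\to0$. Finally, if $T_0(a,b)=q_i$, then $\pi_0(a)\pi_0(b)\ge q_iq_{i-1}=q_i^{1+\eta/2}$, and hence
\[
\frac{T_0(a,b)}{(\pi_0(a)\pi_0(b))^{1/p}}\le q_i^{1-(1+\eta/2)/(1+\eta)}\to0.
\]

Fix $\epsilon$ so that $\delta\le\eta$. Since $\|\cdot\|_p\le\|\cdot\|_2$, inequality \eqref{eq:delta} gives the $L^2$ bound. For arbitrary $f,g$, it gives
\[
\langle f,T_0g\rangle\le\E f\cdot\E g+\eta\,\|f-\E f\|_p\|g-\E g\|_p\le\|f\|_p\|g\|_p,
\]
where the last step uses Cauchy--Schwarz and Fact~\ref{fct:hyper}(3).
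\end{proof}

A \emph{leaf} is an element of $V=\{-D,\dots,D\}^t$, which we equip with the measure $\pi_0^t$, the coupling $T_0^{\otimes t}$, and the metric
\[
\rho(a,b)=\frac{\|a-b\|_\infty}{4D}\le\frac12.
\]
We choose the constant $t$ so large that two independent leaves $a,b$ have a coordinate $c$ with $|a_c|=D$ and $b_c=0$, except with probability $10^{-4}$. By Corollary~\ref{cor:universal}, $\rho$ has a representation whose length and alphabet depend only on $D$ and $\eta$.

\subsection{Proof of Construction~\ref{con:gadget}}

Let $r=2\lceil(\log M)^{2/5}\rceil$. We need a linear code $\Ccal\subseteq\F_2^r$ with $r/2$ generators, and a vector $\xi\in\F_2^r$, such that all nonzero vectors of $\Ccal^\perp$ and all vectors of $\xi+\Ccal$ have weight at least $r/10$. At most $2^{0.47r}$ vectors have weight below $r/10$. Each nonzero one is orthogonal to $r/2$ random generators with probability $2^{-r/2}$, so a suitable $\Ccal$ exists. A suitable $\xi$ exists because $2^{r/2}\cdot2^{0.47r}<2^r$.

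Let $\Omega_i=V^{r^i}$. A vector $h\in\F_2^{r^i}$ acts on $\Omega_i$ by negating the leaves in its support; we call this a \emph{flip}. Define a subspace $\Hcal_i$ of cheap flips and an expensive flip $\phi_i$ by $\Hcal_0=\{0\}$, $\phi_0=1$, and
\[
\Hcal_{i+1}=\Hcal_i^{\,r}+\{c\otimes\phi_i:c\in\Ccal\},\qquad\phi_{i+1}=\xi\otimes\phi_i.
\]

\begin{claim}\label{clm:code}
The following hold for every $i$.
\begin{enumerate}[label=(\alph*)]
\item Every vector of $\phi_i+\Hcal_i$ has weight at least $(r/10)^i$.
\item Every $\chi\in\Hcal_i^\perp$ with $\chi\cdot\phi_i=1$ has weight at least $(r/10)^i$.
\end{enumerate}
\end{claim}

\begin{proof}
Both are trivial for $i=0$. For the induction step, split vectors of length $r^{i+1}$ into $r$ parts.

For (a), a vector of $\phi_{i+1}+\Hcal_{i+1}$ has its $j$-th part in $(\xi+c)_j\phi_i+\Hcal_i$, for some $c\in\Ccal$. At least $r/10$ indices have $(\xi+c)_j=1$.

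For (b), every part $\chi_j$ lies in $\Hcal_i^\perp$, and the vector $(\chi_j\cdot\phi_i)_j$ lies in $\Ccal^\perp$. This vector is nonzero, because its inner product with $\xi$ is $1$. So at least $r/10$ parts have $\chi_j\cdot\phi_i=1$.
\end{proof}

\begin{proof}[Proof of Construction~\ref{con:gadget}]
Take $\Omega=\Omega_3$, $\Hcal=\Hcal_3$, and $\phi=\phi_3$. Let $\pi$ be the product measure and let $T$ apply $T_0$ to every coordinate of every leaf. The transition $S_b$ applies $T$ and then a uniformly random flip from $b\phi+\Hcal$.

\step{The couplings.}
By Fact~\ref{fct:hyper}(1), $T$ is $\eta$-hypercontractive. Flips preserve $\pi$, so $S_0$ and $S_1$ are $\eta$-hypercontractive too. This is Item (1).

Decompose $L^2(\pi)$ into orthogonal subspaces indexed by $\chi\in\F_2^{r^3}$, where a flip $h$ acts on the $\chi$-th subspace as $(-1)^{\chi\cdot h}$. These subspaces are preserved by $T$, which commutes with flips. On the $\chi$-th subspace, $K_0-K_1$ equals $2T^3$ if $\chi\in\Hcal^\perp$ and $\chi\cdot\phi=1$, and it vanishes otherwise.

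A function in this subspace is odd, and so has mean zero, in each leaf in the support of $\chi$. Thus $T$ has norm at most $2^{-|\chi|}$ on it. By Claim~\ref{clm:code}(b), $\|K_0-K_1\|_{2\to2}\le2\cdot2^{-(r/10)^3}$. Since $r^3=\Theta((\log M)^{6/5})$, Item (2) follows.

\step{The words.}
Start from the representation of $d_0=\rho$. To obtain $d_{i+1}$, average $r$ copies of $d_i$. Then, for each generator $c$ of $\Ccal$, add the flip $c\otimes\phi_i$ as a shortcut of length $1/(Dr)$. Flips are commuting involutions, and they remain symmetries throughout. Let $W$ be the resulting representation of $d_3$, with length $\ell$ and scale $\kappa$.

There are $3r/2$ shortcuts, so the ratio of length to scale is always $2^{O(r)}$. Each shortcut therefore multiplies the length by $2^{O(r)}$, and $\ell=2^{O(r^2)}=M^{o(1)}$. The alphabet has $O(r^3)$ letters. This is Item (5).

Let $\bar\rho$ be the average of $\rho$ over the leaves, and let $\rho^*(\omega,\omega')=\min_{h\in\Hcal}\bar\rho(\omega,h\omega')$. In each of the three rounds the shortcuts have total length $1/(2D)$. So \eqref{eq:shortcuts} gives, by induction,
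\[
\rho^*\le d_3\le\rho^*+\frac3{2D}.
\]

\step{Close pairs.}
Each application of $T$ moves every coordinate by at most one. Hence for $(\omega,\omega')$ in the support of $K_b$, there is a flip $h\in b\phi+\Hcal$ with $\bar\rho(h\omega,\omega')\le3/(4D)$. For $b=0$ this gives $d_3(\omega,\omega')\le3/D$, and Item (3) follows.

\step{Far pairs.}
Let $(\omega,\omega')$ have law $K_1$. A leaf $a$ of $\omega$ has $\|a\|_\infty=D$, and so $\rho(a,-a)=1/2$, except with probability $10^{-4}$. By Hoeffding's inequality, at most a $5\cdot10^{-4}$ fraction of the leaves are exceptions, except with probability $e^{-\Omega(r^3)}\le M^{-3}$. By Claim~\ref{clm:code}(a), every flip in $\phi+\Hcal$ negates at least a $10^{-3}$ fraction of the leaves. Therefore
\[
\rho^*(\omega,\omega')\ge\rho^*(\omega,\phi\omega)-\frac3{4D}\ge\frac1{4000}-\frac3{4D}\ge\frac1{5000}.
\]

Now let $\omega$ and $\omega'$ be independent. By the choice of $t$, corresponding leaves $a,b$ satisfy both $\rho(a,b)\ge1/4$ and $\rho(a,-b)\ge1/4$, except with probability $10^{-4}$. The same concentration bound gives $\rho^*(\omega,\omega')\ge1/5$, except with probability $M^{-3}$. Since $\id(W(\omega),W(\omega'))\ge\kappa\rho^*(\omega,\omega')$, Item (4) holds in both cases.
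\end{proof}

\section{Weighted Edit Distance}\label{sec:weighted}

We prove Items (1) and (3) of Theorem~\ref{thm:weighted}; Item (2) is proved in Appendix~\ref{app:upper}. We may assume that $k$ is large.

In both constructions, every edit involving the letter $\#$ has infinite cost. The two strings consist of the same number of \emph{cells}, each with a single $\#$ at its end. An alignment of finite cost must therefore align the cells one by one. In particular, an optimal alignment of a padding restricts to an optimal alignment of the original pair, and costs nothing elsewhere. Strings can be lengthened by appending copies of $\#$.

We prove the bounds for sketches with error $2/5$ on strings of length $O(k^3)$. The streaming bounds then follow from Theorem~\ref{thm:simulation}, because an algorithm with $s\le k^2$ bits needs to handle only paddings of length $O(k^5)$.

\subsection{Recovering the Edits}

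\begin{proof}[Proof of Theorem~\ref{thm:weighted}(1)]
The alphabet is $\{0,1,\square,\blacksquare,\#\}$. Substituting $\blacksquare$ and $\square$ for each other costs $1$. Every other edit involving $\blacksquare$ or $\#$ has infinite cost, and all remaining edits cost $1$.

Let $g=\lfloor(k-1)/4\rfloor$, and draw independent uniform secrets $\sigma_{ij}\in\bin^g$ for $1\le i,j\le g$. Form a base string from $g^2$ cells in a fixed order, where cell $(i,j)$ is
\[
\square\,\sigma_{ij}\,\square\,\#.
\]
Obtain $x^i$ by changing the first letter of every cell $(i,\cdot)$ to $\blacksquare$. Obtain $y^j$ by changing the first letter of every cell $(\cdot,j)$ to $0$.

Compare $x^i$ with $y^j$. The $2(g-1)$ cells changed in only one string cost $1$ each. In cell $(i,j)$ we must align $\blacksquare\,\sigma_{ij}\,\square$ with $0\,\sigma_{ij}\,\square$. The only possible partner of $\blacksquare$ is the final $\square$. So the letters $0\,\sigma_{ij}$ must be inserted, and this cell costs $2g+3$. Thus $\ed^w(x^i,y^j)=4g+1\le k$, and every optimal edit sequence spells out $\sigma_{ij}$.

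Let $\Pi$ consist of Alice's messages for $x^1,\dots,x^g$ and Bob's messages for $y^1,\dots,y^g$, all under the same public coins. From $\Pi$ and the coins, each $\sigma_{ij}$ can be recovered with probability at least $3/5$. The secrets are independent, so Fano's inequality gives
\[
2gs\ge I(\sigma;\Pi\mid\text{coins})\ge\sum_{i,j}I(\sigma_{ij};\Pi\mid\text{coins})\ge g^2\left(\tfrac35g-1\right).
\]
Hence $s=\Omega(k^2)$.
\end{proof}

The proof is unchanged if $\infty$ is replaced by any cost larger than $k$.

\subsection{Only the Distance}

\begin{proof}[Proof of Theorem~\ref{thm:weighted}(3)]
Let $g=\lfloor k/16\rfloor$ and $h=\lfloor\sqrt k/4\rfloor$. The letters are $\square,\bot,\mathtt B,\mathtt C,\#$, together with $t$ and $\blacksquare_t$ for $1\le t\le h$. The substitutions
\[
\mathtt C\leftrightarrow\square,\qquad\mathtt C\leftrightarrow\mathtt B,\qquad\blacksquare_t\leftrightarrow\square,\qquad\blacksquare_t\leftrightarrow t
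\]
cost $1$. Every other edit involving $\mathtt C$, $\#$, or some $\blacksquare_t$ has infinite cost, and all remaining edits cost $1$.

Draw independent uniform bits $\sigma_{ij}[u,t]$ for $1\le i,j\le g$ and $1\le u,t\le h$. Cell $(i,j)$ of the base string is
\[
\square\square\square\;\bot R_1\bot R_2\bot\cdots\bot R_h\bot\;\#,
\]
where the $t$-th letter of $R_u$ is $t$ if $\sigma_{ij}[u,t]=1$, and is $\bot$ otherwise. Obtain $x^{i,t}$ by replacing $\square\square\square$ with $\mathtt C\,\blacksquare_t\,\mathtt C$ in every cell $(i,\cdot)$. Obtain $y^{j,u}$ by replacing, in every cell $(\cdot,j)$, the prefix $\square\square\square$ with $\bot\bot\bot$ and each of the two letters flanking $R_u$ with $\mathtt B$.

The cells changed in only one string cost at most $8g$ in total. In cell $(i,j)$, the two letters $\mathtt C$ must be aligned with the two letters $\mathtt B$. This forces $\blacksquare_t$ to be aligned with a letter $t$ inside $R_u$. If $\sigma_{ij}[u,t]=0$, this is impossible and $\ed^w(x^{i,t},y^{j,u})=\infty$. Otherwise
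\[
\ed^w(x^{i,t},y^{j,u})\le8g+2(h^2+h+5)\le k.
\]

So $2gh$ messages allow each of $g^2h^2$ independent bits to be guessed with probability at least $3/5$. As before, $2ghs\ge g^2h^2(1-H(2/5))$, where $H$ is the binary entropy. Hence $s=\Omega(k^{3/2})$.
\end{proof}

\section{Discussion}\label{sec:discussion}

Once a stream is long compared with the memory, reading the second string after the first gives no advantage over sketching the two separately. We used this to prove a polynomial lower bound for approximation and a tight bound for weighted edit distance. Several questions remain.
\begin{itemize}
\item \textbf{Unit costs.} We do not know whether $\Qscr_{n,k}$ has sketches of size $\tilde O(k)$. The argument of Section~\ref{sec:weighted} depends on a failure of the triangle inequality, and we could not remove this. By Corollary~\ref{cor:exact}, an $\tilde O(k)$-space one-pass algorithm would yield such sketches.
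\item \textbf{The exponent.} In our hard instances the distance is about $n^{2/3}$, and the two natural costs balance: sampling about $n^{1/3}$ positions to find the active record, and a birthday search inside it. This suggests that $1/3$ is the right exponent, but we have no matching algorithm.
\item \textbf{Larger factors.} The representation in Corollary~\ref{cor:universal} is very long, so our proof does not reach even logarithmic factors. Any sketching lower bound for a larger factor would transfer to streams through Theorem~\ref{thm:simulation}.
\item \textbf{Weighted distance without the edits.} The complexity of deciding whether $\ed^w(x,y)\le k$ lies between $\Omega(k^{3/2})$ and $\tilde O(k^2)$.
\end{itemize}

\appendix

\section{Proof of Lemma~\ref{lem:binary}}\label{app:binary}

This is a standard random-coding argument.

\begin{proof}
The upper bound holds for any encoding. Let $L=1000\lceil\log_2|\Gamma|\rceil$ and choose the codewords uniformly at random. A \emph{piece} is a substring of length $m=L/10$ of a codeword. Two pieces are independent if they come from different letters, or if their offsets differ by at least $m$. Two independent pieces have $\id\le m/50$ with probability at most $\binom m{m/100}^22^{-0.99m}\le2^{-0.8m}$. There are at most $|\Gamma|^2L^2$ pairs of pieces, so we can fix an encoding in which this never happens.

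Let $|x|=|y|=n$. An optimal indel alignment cuts $\mathsf{enc}(y)$ into consecutive strings $z_1,\dots,z_n$ such that the costs $c_i=\id(\mathsf{enc}(x_i),z_i)$ sum to $\id(\mathsf{enc}(x),\mathsf{enc}(y))$. Call $i$ \emph{cheap} if $c_i\le L/3000$.

If $i$ is cheap, then $0.9L\le|z_i|\le1.1L$, so $z_i$ overlaps some codeword $\mathsf{enc}(y_j)$ in at least $L/3$ positions. Take the first $m$ positions of this overlap. Compare them with the piece of $\mathsf{enc}(x_i)$ that has the same offset as they have in $z_i$. The alignment leaves at most $c_i$ letters unmatched and displaces every letter by at most $c_i$. So the two pieces have $\id\le6c_i\le m/50$. By the choice of the encoding, $x_i=y_j$, and $z_i$ starts within $m$ positions of the start of $\mathsf{enc}(y_j)$.

The starts of different cheap $z_i$ are at least $0.9L$ apart. Thus $i\mapsto j$ is strictly increasing and gives a common subsequence of $x$ and $y$. Hence at least $\id(x,y)/2$ indices are not cheap, and each costs more than $L/3000$.
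\end{proof}

\section{Proof of Theorem~\ref{thm:weighted}(2)}\label{app:upper}

We follow the plan of Bhattacharya and Kouck\'y \cite{BK23}: cut both strings consistently into compressible blocks, and recover the blocks that differ. Their theorem is stated for unit costs, so we give a short decomposition that respects any fixed alignment. Blocks are located by the binary-tree technique of \cite{BZ16}. We make no claim about running time, and we use two known results.

\begin{fact}[\cite{RRRS13}]\label{fct:lz}
A string of length at most $n$ that has at most $\Lambda\ell$ distinct substrings of each length $\ell$ has an LZ77 parse with $O(\Lambda\log n)$ phrases.
\end{fact}

\begin{fact}[{\cite[Section A.3]{KNPWWY17}}]\label{fct:sparse}
For vectors in $\bin^N$ there is a linear sketch of $O(t\log N)$ bits, computable in a stream, with the following property. From the sketches of $z$ and $z'$, the decoder recovers $z-z'$ if it has at most $t$ nonzero entries. Otherwise it reports failure with probability at least $0.99$.
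\end{fact}

\begin{proof}[Proof of Theorem~\ref{thm:weighted}(2)]
Let $L=\lfloor\log_2n\rfloor+1$. For each power of two $\ell\le n$, mark every string of $\Sigma^\ell$ independently with probability $1/(100kL\ell)$. Scan the input from left to right, and close the current block as soon as it has a marked suffix. What remains at the end, possibly nothing, is the last block.

\step{Blocks are compressible.}
Let $\Lambda=1000kL^2$. A fixed string with at least $\Lambda\ell$ distinct substrings of length $\ell$ avoids all marks with probability at most $e^{-10L}$. Take a union bound over the substrings of $x$ and $y$ and over $\ell$. With probability at least $0.99$, every proper prefix of every block has at most $\Lambda\ell$ distinct substrings of each power-of-two length $\ell$.

It then has $O(\Lambda\ell)$ distinct substrings of every length $\ell$, since all but fewer than $2\ell$ occurrences extend to the next power of two. By Fact~\ref{fct:lz}, every block and each of its prefixes has an LZ77 code of $O(k\log^4n)$ bits. The encoder gives up if a longer code is needed.

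\step{Blocks respect an optimal alignment.}
Suppose that $\ed^w(x,y)\le k$, and fix an optimal alignment. It makes at most $k$ edits. Call an occurrence of a substring in either string \emph{intact} if the alignment matches it, letter by letter, with an equal contiguous substring of the other. At most $2k\ell$ occurrences of length $\ell$ are not intact. So with probability at least $0.98$, all marked occurrences are intact.

Assume this, and suppose that the current blocks of $x$ and $y$ begin at a point where the alignment splits. The alignment gives a bijection between the later marked occurrences in $x$ and those in $y$, and this bijection preserves the order of right endpoints. Hence either both blocks are the last ones, or they end at letters matched to each other. By induction, $x$ and $y$ have equally many blocks $x_t,y_t$, and the alignment splits along them. Thus $x_t\ne y_t$ for at most $k$ indices, and $\sum_t\ed^w(x_t,y_t)=\ed^w(x,y)$.

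\step{The sketch.}
Append empty blocks until their number is the least power of two exceeding $n$. Let $h$ be a public random function into the integers modulo a prime of size $\Theta(n^3+10^4)$. Alice forms two sets:
\begin{itemize}
\item the pairs $(t,\text{code of }x_t)$;
\item for each dyadic interval $J$ of at least two block indices, the triple consisting of $J$, the sum $\sum_{t\in J}h(t,x_t)$, and the total length of the blocks in the left half of $J$.
\end{itemize}
Bob does the same. They sketch the indicator vectors of these sets by Fact~\ref{fct:sparse}, allowing $2k$ differences in the first set and $2k(L+1)$ in the second. The size is $O(k^2\log^4n)$. In a stream, the only further memory needed is the code of the current block and $O(L)$ running sums.

\step{Decoding.}
If an encoder gave up or a recovery fails, the referee reports ``error''. Otherwise he learns all pairs of differing blocks. With probability at least $0.99$, every dyadic interval containing such a pair has different hash sums on the two sides, so its triples are recovered as well. Adding up the lengths of left halves gives the position of each differing block in $x$ and in $y$.

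The referee aligns each differing pair optimally, which gives a valid alignment of $x$ and $y$. He outputs its edits if the cost is at most $k$, and reports ``error'' otherwise. If $\ed^w(x,y)\le k$, the alignment is optimal by the second step. The total failure probability is below $1/3$.
\end{proof}

\end{document}
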